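# Beating the Submodular Width with Non-Shannon Information Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fixed pattern can be detected in an input of size $m$ in time roughly $m^w$, where $w$ is the submodular width of the pattern. It has been asked whether this exponent is optimal for combinatorial algorithms, and whether it always equals the entropic width. We use the Copy Lemma to show that both answers are no. For each $k$ we give a graph of submodular width $85k/3$ whose copies can be detected, counted, or optimized over in time $O(m^{85k/3-2k/51})$. The algorithm is deterministic and works over every commutative semiring. We then show that every non-Shannon inequality produces such a speedup for some hypergraph, and that equality of the two widths is undecidable. Finally, we apply the method to functional dependencies, where it lowers the exponent from $w$ to $O(w^{0.97})$ on an infinite family of queries.

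## I. Introduction

For jointly distributed finite random variables indexed by a finite set $V$, let $h(S)$ be the entropy of the variables in $S\subseteq V$. Write $ST$ for $S\cup T$, and put
$$h(S|T):=h(ST)-h(T),$$
$$I(S;T|W):=h(SW)+h(TW)-h(W)-h(STW).$$
Then $h(\emptyset)=0$, and $h$ satisfies the Shannon inequalities
$$I(S;T|W)\ge 0\qquad(S,T,W\subseteq V).$$
Any set function with these two properties is a *polymatroid*. A limit of entropy functions is *almost entropic*. The almost entropic functions on $n$ variables form a closed convex cone $\bar\Gamma^*_n$ [13].

A *pattern*, or join query, is a hypergraph $G$ with no isolated vertex. An *instance of size* $m\ge2$ gives each edge $e$ a relation with at most $m$ tuples, whose coordinates are indexed by $e$. A *solution* assigns a value to each vertex so that its restriction to every edge lies in the corresponding relation. When $G$ is a graph, the solutions are the colored copies of $G$ in a host graph with $O(m)$ edges.

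Each tuple may carry a weight in a commutative semiring. The *value* of the instance is the sum, over all solutions, of the product of the weights of their tuples. Detecting a solution, counting solutions, and finding the minimum total weight are special cases. Throughout, the pattern is fixed and a semiring operation takes unit time.

**Definition 1.** A *tree decomposition* of $G$ is a tree whose nodes carry sets of vertices, called *bags*. Every edge must lie in some bag, and the bags containing any one vertex must form a subtree.

**Definition 2.** A polymatroid $h$ on the vertices of $G$ is *edge-dominated* if $h(e)\le1$ for every edge $e$. The *submodular width* of $G$ is
$$\operatorname{subw}(G):=\max_h\ \min_{\mathcal T}\ \max_{B\text{ a bag of }\mathcal T}h(B),$$
where $h$ ranges over edge-dominated polymatroids and $\mathcal T$ over tree decompositions. The *entropic width* $\operatorname{entw}(G)$ is defined in the same way, with $h$ also required to be almost entropic.

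Submodular width was introduced by Marx [10], who gave an algorithm with exponent $O(\operatorname{subw}(G))$. The PANDA algorithm [2] attains the width itself.

**Theorem 1 (Abo Khamis, Ngo, Suciu).** *Whether an instance of $G$ has a solution can be decided in time $m^{\operatorname{subw}(G)}(\log m)^{O(1)}$.*

Conditional lower bounds match this exponent for many patterns. See Fan, Koutris, and Zhao [6], and Bringmann and Gorbachev [4]. Fast matrix multiplication can do better [1], but it needs subtraction and is not available over a general semiring. Entropic width, for its part, determines the size of tropical circuits computing the value [7]. Two questions have remained from this work.

1. Is $\operatorname{subw}(G)$ the best exponent of a combinatorial algorithm, for every $G$?
2. Is $\operatorname{entw}(G)=\operatorname{subw}(G)$ for every $G$?

To our knowledge, the closest earlier results are in [2]. There the Zhang-Yeung inequality [14] separates entropic from polymatroid size bounds for disjunctive rules and for joins with functional dependencies. Neither separation answers the questions above, because a pattern has no dependencies and its bags cannot be prescribed freely.

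We answer both questions in the negative. Our tool is the Copy Lemma, in the form developed by Dougherty, Freiling, and Zeger [5], which is recalled in Section II. In Section III it is used to cover the solutions of a small pattern by a few short lists.

The main new step is the extension rule of Section IV. It enlarges a pattern so that a tree decomposition must pay for one set from a prescribed family, and may choose which one. In Section V the rule gives graphs of submodular width $85k/3$ whose entropic width and running-time exponent are at most $481k/17$. The word "combinatorial" has no agreed definition, but our algorithm uses only enumeration, table lookup, and the two semiring operations.

In Section VI we show that every non-Shannon inequality gives a separation of this kind, and deduce that equality of the widths is undecidable.

In Section VII we allow functional dependencies. The polymatroid and entropic exponents in the examples of [2] differ by a constant factor. We make this factor grow polynomially, and we obtain the same polynomial saving in the exponent of the running time.

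## II. The Copy Lemma

The two results of this section are known. Their proofs are short, so we include them.

**Lemma 2 (Copy Lemma [14], [5]).** *Any joint distribution of $A,B,C,D$ can be extended by a random variable $R$ such that*

- *(C1) $(A,B,R)$ is distributed as $(A,B,C)$;*
- *(C2) $I(R;CD|AB)=0$.*

*Proof.* Given the values $a,b,c,d$, draw $R$ from the conditional distribution of $C$ given $A=a$ and $B=b$. ∎

That a single copy suffices for the next inequality was shown in [5].

**Theorem 3 (Zhang-Yeung Inequality).** *Every almost entropic $h$ satisfies, for all sets $A,B,C,D$,*
$$\begin{aligned}&2h(A)+2h(B)+h(C)+h(CD)+4h(ABC)+h(ABD)\\&\qquad\le 3h(AB)+3h(AC)+3h(BC)+h(AD)+h(BD).\end{aligned}\tag{1}$$

*Proof.* By continuity we may assume that $h$ is an entropy function. Take $R$ from Lemma 2, and put
$$\iota=I(R;AB),\qquad\delta=I(R;A|B)+I(R;B|A).$$
For $T=C$ and for $T=D$,
$$\begin{aligned}\iota-I(R;T)&=I(R;A|T)+I(R;B|AT)&&\text{[from (C2)]}\\&\le I(A;B|T)+I(R;A|BT)+I(R;B|AT)\\&\le I(A;B|T)+I(R;AT|B)+I(R;BT|A)\\&=I(A;B|T)+\delta.&&\text{[from (C2)]}\end{aligned}$$
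Also, by (C2),
$$I(R;C)+I(R;D)\le I(R;CD)+I(C;D)\le\iota+I(C;D).$$
Adding these three inequalities gives
$$\iota\le I(A;B|C)+I(A;B|D)+I(C;D)+2\delta.$$
Substitute the identity $\iota=\delta+I(A;B)-I(A;B|R)$, and then replace $R$ by $C$ using (C1). The result is
$$I(A;B)\le2I(A;B|C)+I(A;C|B)+I(B;C|A)+I(A;B|D)+I(C;D),$$
which expands to (1). ∎

The five pairs on the right of (1) are the edges of a graph, the *diamond*.

The *Vámos matroid* [11] has eight elements, grouped into pairs $A,B,C,D$. The five sets $AB,AC,BC,AD,BD$ have rank 3, and every other set $S$ has rank $\min(|S|,4)$. For this rank function the left side of (1) is 34 and the right side is 33.

## III. Covering Solutions by Short Lists

**Definition 3.** A *core* is a pattern $G$ together with sets of vertices $X_1,\dots,X_p$, called *targets*. Let $\sigma$ be the maximum of $\min_i h(X_i)$ over edge-dominated polymatroids $h$. Let $\tau$ be the same maximum over edge-dominated almost entropic $h$.

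Both maxima exist by compactness. The following greedy argument is from [2].

**Lemma 4.** *Let $J$ be the set of solutions of an instance of $G$. There is a set $J'\subseteq J$ with $|J'|\le m^\tau$ such that every member of $J$ agrees on some target with some member of $J'$. Given $J$, the set $J'$ and these agreements can be found in time $O(|J|\,m^\tau)$.*

*Proof.* Scan $J$. Keep a solution if it differs, on every target, from every solution kept before it. Let $J'$ be the set of kept solutions. The covering property is immediate.

If $J'$ is nonempty, let $h$ be the entropy function of a uniform member of $J'$, with logarithms to base $m$. Then $h$ is almost entropic and edge-dominated. Projection to each target is injective on $J'$, so $h(X_i)=\log_m|J'|$ for all $i$. Hence $\log_m|J'|\le\tau$. ∎

Let $G_k$ consist of $2k$ disjoint diamonds, on the vertices $A_j,B_j,C_j,D_j$ and $A'_j,B'_j,C'_j,D'_j$ for $1\le j\le k$. Put $A=\{A_1,\dots,A_k\}$, and define $B,C,D,A',B',C',D'$ similarly. The nine targets are
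$$AA',\ \ BB',\ \ CC',\ \ CD,\ \ C'D',\ \ ABC,\ \ A'B'C',\ \ ABD,\ \ A'B'D'.$$
For $k=1$ this is essentially the eight-variable disjunctive rule of [2].

**Lemma 5.** *The core $G_k$ has $\sigma\le4k/3$ and $\tau\le22k/17$.*

*Proof.* Let $h$ be edge-dominated. Each of $AB,AC,BC,AD,BD$, primed or unprimed, is a union of $k$ edges and so has value at most $k$.

By submodularity, $h(A)+h(ABC)\le h(AB)+h(AC)\le2k$. Adding the primed version gives
$$h(AA')+h(ABC)+h(A'B'C')\le4k,$$
which proves the first bound.

Now let $h$ be almost entropic. Add (1) to its primed version and use subadditivity to obtain
$$\begin{aligned}&2h(AA')+2h(BB')+h(CC')+h(CD)+h(C'D')\\&\quad+4h(ABC)+4h(A'B'C')+h(ABD)+h(A'B'D')\le22k.\end{aligned}$$
The coefficients on the left sum to 17. ∎

## IV. An Extension Rule for Patterns

A *link* from a vertex $v$ to a vertex $w$ consists of two new vertices, each joined by an edge to $v$ and to $w$ and to nothing else.

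**Rule.**

*Given:* a core $G$ with vertex set $V$ and targets $X_1,\dots,X_p$, where $p\ge3$, and an integer $s\ge1$.

*Get:* the pattern $\widehat G$ formed by adding to $G$

- a complete graph on a new vertex set $U$, divided into groups $U_1,\dots,U_p$ of $2s$ vertices each;
- a link from $v$ to $u$ whenever $v\in X_i$ and $u\in U_i$;
- one link, in either direction, for each pair of distinct vertices of $V$.

All new edges have two vertices, so $\widehat G$ is a graph whenever $G$ is.

The set $U$ acts as ballast. A bag containing all of $U$ is expensive, and only a little of the core can be added to it. Summing out one group $U_i$ requires only the target $X_i$. Once that group is gone, there is room for the whole core.

**Theorem 6.** *Suppose that $V$ is a union of $\rho$ edges of $G$, and that $\max(0,\rho-s)\le\theta\le s$.*

*(a) If $\sigma\le\theta$, then $\operatorname{subw}(\widehat G)\le ps+\theta$. If $\tau\le\theta$, then $\operatorname{entw}(\widehat G)\le ps+\theta$.*

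*(b) If $\tau\le\theta$, then the value of an instance of $\widehat G$ can be computed in time $O(m^{ps+\theta})$. After the same amount of preprocessing, its solutions can be listed with constant delay.*

*Proof of (a).* For each $i$, take two adjacent bags
$$U\cup X_i\qquad\text{and}\qquad(U\setminus U_i)\cup V.$$
The two ends $v,w$ of any link lie together in one of these bags. For each middle vertex $y$ of the link, attach the bag $\{v,w,y\}$ there. This gives a tree decomposition $\mathcal T_i$ of $\widehat G$.

Let $h$ be edge-dominated. Each group $U_j$ is a union of $s$ edges, so
$$h(U\cup X_i)\le ps+h(X_i),$$
$$h((U\setminus U_i)\cup V)\le(p-1)s+\rho\le ps+\theta.$$
The remaining bags have value at most $2\le ps$. Under either hypothesis, applied to the restriction of $h$ to $V$, some $i$ has $h(X_i)\le\theta$. Use $\mathcal T_i$ for this $i$. ∎

*Proof of (b).* Every vertex lies in an edge, so we may assume that its values lie in $\{1,\dots,m\}$. Store the weights of each new edge as an $m\times m$ table $W$, with zero for absent tuples.

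*Step 1.* For each link from $v$ to $w$, with middle vertices $y_1,y_2$, tabulate
$$L_{vw}(a,b)=\prod_{j=1}^2\ \sum_c W_{vy_j}(a,c)\,W_{y_jw}(c,b).\tag{2}$$
This removes the middle vertices in time $O(m^3)$. The remaining *factors* are the weights on the edges of $G$, the weights on the edges inside $U$, and the tables $L_{vw}$.

*Step 2.* List the set $J$ of solutions of the core $G$, with their weights. Trying all tuples on the $\rho$ covering edges and scanning the other relations takes time $O(m^{\rho+1})$, and shows that $|J|\le m^\rho$. Now apply Lemma 4, in time $O(m^{\rho+\theta})$. For each $\varphi\in J$, record one index $i(\varphi)$ and one $\varphi'\in J'$ that agrees with $\varphi$ on $X_{i(\varphi)}$.

*Step 3.* Fix a perfect matching in each $U_i$. Let $\Psi_i$ be the set of assignments to $U_i$ that satisfy its $s$ matching edges, and put $\Psi_{-i}=\prod_{j\ne i}\Psi_j$. Then $|\Psi_i|\le m^s$.

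Let $\Pi_i$ be the product of the factors that involve a vertex of $U_i$, and let $\Pi'_i$ be the product of all other factors. Then $\Pi_i$ depends only on the values on $U\cup X_i$, while $\Pi'_i$ does not depend on the values on $U_i$. For every $i$, every $\eta\in J'$, and every $\psi\in\Psi_{-i}$, tabulate
$$F_i(\eta,\psi)=\sum_{\chi\in\Psi_i}\Pi_i(\eta,\psi,\chi).\tag{3}$$
Since $|J'|\le m^\theta$, this takes time $O(m^{ps+\theta})$.

*Step 4.* Output
$$\sum_{\varphi\in J}\ \sum_{\psi\in\Psi_{-i(\varphi)}}\Pi'_{i(\varphi)}(\varphi,\psi)\,F_{i(\varphi)}(\varphi',\psi).\tag{4}$$
This takes time $O(m^{\rho+(p-1)s})$.

For $i=i(\varphi)$ we have $\Pi_i(\varphi',\psi,\chi)=\Pi_i(\varphi,\psi,\chi)$, because $\varphi'$ and $\varphi$ agree on $X_i$. Expanding (4) by distributivity therefore gives the weight of each solution of $\widehat G$ exactly once, and all other terms are zero.

Since $\rho\le s+\theta\le2s$, the exponents $3$, $\rho+1$, and $\rho+\theta$ are at most $3s\le ps$. Also $\rho+(p-1)s\le ps+\theta$. This proves the time bound.

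To list the solutions, run the algorithm over the Boolean semiring, and store with each sum a list of its nonzero terms. A solution corresponds to exactly one choice of a nonzero term in (4), then in the relevant sum (3), and then in each relevant sum in (2). Every partial choice extends, and the number of choices in a solution is bounded. Nested loops over these lists therefore have constant delay. ∎

We next show that no tree decomposition avoids the targets. Give each $v\in V$ two *halves* $v^1,v^2$, and for $S\subseteq V$ put
$$\widetilde S=\{v^1,v^2:v\in S\}.$$

**Theorem 7.** *Let $f$ be a polymatroid on $\widetilde V$. Suppose that $f(z)\le1/3$ for every element $z$, that $f(\widetilde e)\le1$ for every edge $e$ of $G$, and that $f(\widetilde X_i)\ge\theta$ for every $i$. Then*
$$\operatorname{subw}(\widehat G)\ge ps+\theta.$$
*If $f$ is almost entropic, then the same bound holds for $\operatorname{entw}(\widehat G)$.*

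*Proof.* We spread the elements of $\widetilde V\cup U$ over connected sets of vertices, as in the embeddings of [10] and [6]. Give each vertex $x$ of $\widehat G$ a set of labels $\lambda(x)$:

- a vertex $v\in V$ gets $\{v^1,v^2\}$;
- a vertex $u\in U$ gets $\{u\}$;
- the two middle vertices of a link from $v$ get $\{v^1\}$ and $\{v^2\}$.

With $\lambda(S)=\bigcup_{x\in S}\lambda(x)$, define
$$h(S)=f(\lambda(S)\cap\widetilde V)+\tfrac12|\lambda(S)\cap U|.$$
This function arises from $f$ by adding independent variables and then grouping variables. So it is a polymatroid, and it is almost entropic if $f$ is.

Edges of $G$ have value at most 1 by hypothesis, and edges inside $U$ have value 1. An edge of a link has value at most $1/3+2/3$. Thus $h$ is edge-dominated.

Fix a tree decomposition. For a label $z$, let $T_z$ be the set of nodes whose bags contain a vertex labelled $z$. The vertices labelled $z$ form a star or a single vertex, so $T_z$ is a subtree. If two labels occur on the same vertex or on adjacent vertices, their subtrees meet. By construction this happens for

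1. any two labels in $\widetilde V$;
2. any two labels in $U$;
3. any $u\in U_i$ and any $z\in\widetilde X_i$.

Pairwise intersecting subtrees of a tree have a common node. Hence some node $t_0$ lies in $T_z$ for all $z\in\widetilde V$, and $\bigcap_{u\in U}T_u$ is nonempty. Let $t$ be the node of this intersection nearest to $t_0$. We claim that the bag at $t$ carries all the labels of $U\cup\widetilde X_i$, for some $i$.

If $t=t_0$, it carries every label. Otherwise let $t'$ be the neighbor of $t$ on the path to $t_0$. By the choice of $t$, there are $i$ and $u\in U_i$ with $t'\notin T_u$. Then $T_u$ lies entirely on the side of the tree edge $tt'$ that contains $t$. For $z\in\widetilde X_i$, the subtree $T_z$ contains $t_0$ and meets $T_u$, so it contains $t$. This proves the claim.

The bag at $t$ therefore has value at least $\tfrac12|U|+f(\widetilde X_i)\ge ps+\theta$. ∎

## V. An Infinite Family of Graphs

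Let $P_k$ be the graph obtained by applying the rule to the core $G_k$, with $s=3k$.

**Theorem 8.** *For every $k\ge1$,*
$$\operatorname{subw}(P_k)=\frac{85k}{3},\qquad\operatorname{entw}(P_k)\le\frac{481k}{17}=\operatorname{subw}(P_k)-\frac{2k}{51}.$$
*Over any commutative semiring, the value of an instance of $P_k$ can be computed deterministically in time $O(m^{481k/17})$. After the same amount of preprocessing, its solutions can be listed with constant delay.*

*Proof.* Here $p=9$, so $ps=27k$. Each diamond is a union of two edges, so $\rho=4k$. Thus Theorem 6 applies whenever $k\le\theta\le3k$.

By Lemma 5, the choice $\theta=4k/3$ gives $\operatorname{subw}(P_k)\le85k/3$. The choice $\theta=22k/17$ gives the bound on the entropic width and both algorithms.

For the lower bound, place a Vámos matroid on the eight halves of each diamond. Let $f$ be one third of the rank function of the direct sum of these $2k$ matroids. Each element has value $1/3$, each edge has value 1, and each of the nine targets has value $4k/3$. Theorem 7 gives $\operatorname{subw}(P_k)\ge27k+4k/3$. ∎

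This answers both questions of Section I. The algorithm never constructs the copy variable. The copy is used only to prove that the list $J'$ is short.

## VI. Connection with the Structure of $\bar\Gamma^*_n$

The rule is not tied to the Zhang-Yeung inequality.

**Theorem 9.** *From an integer-valued polymatroid $g$ on $N=\{1,\dots,n\}$, one can effectively construct a pattern $P_g$ such that*
$$\operatorname{entw}(P_g)=\operatorname{subw}(P_g)\iff g\in\bar\Gamma^*_n.$$
*If $g\notin\bar\Gamma^*_n$, then for some $\varepsilon>0$ the value of an instance of $P_g$ can be computed in time $O(m^{\operatorname{subw}(P_g)-\varepsilon})$.*

*Proof.* Put $r=3g(N)+3$, and let $K$ be a set of $2r$ new vertices. Define a core on $N\cup K$ as follows, where $S$ ranges over all subsets of $N$, including the empty set.

- The edges are the sets $S\cup K'$ with $K'\subseteq K$ and $|K'|=r-g(S)$.
- The targets are the sets $S\cup K''$ with $K''\subseteq K$ and $|K''|=2r-g(S)$.

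Repeat a target if necessary so that $p\ge3$. Three edges cover the core. Let $P_g$ be the result of the rule with $s=2$, so that Theorem 6 applies for $1\le\theta\le2$.

Each target is a union of two edges, so $\sigma\le2$. For a set of halves, let $S\cup K'$ be the set of vertices with at least one half in it, and give it the value $(g(S)+|K'|)/r$. This defines a polymatroid $f$ satisfying the hypotheses of Theorem 7 with $\theta=2$. Hence
$$\operatorname{subw}(P_g)=2p+2.$$
If $g$ is almost entropic then so is $f$, and the two widths are equal.

It remains to prove that $\tau=2$ forces $g\in\bar\Gamma^*_n$. The other assertions then follow from Theorem 6 with $\theta=\max(\tau,1)<2$.

So suppose $\tau=2$. After scaling, some almost entropic $h$ is at most $r$ on every edge and at least $2r$ on every target. The set $K$ is a target, and its $r$-element subsets are edges. Thus every partition of $K$ into $r$-element sets $K_1,K_2$ has
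$$h(K_1)=h(K_2)=r,\qquad I(K_1;K_2)=0.$$
Any two disjoint subsets of $K$, each of size at most $r$, extend to such a partition, so their mutual information is zero. It follows that $h$ is additive on subsets of $K$. Since all $r$-element subsets have value $r$, we get $h(K')=|K'|$ for every $K'\subseteq K$.

Fix an $r$-element set $K_1\subseteq K$. Given $S\subseteq N$, choose $K'\subseteq K_1\subseteq K''\subseteq K$ with $|K'|=r-g(S)$ and $|K''|=2r-g(S)$. Since $SK''$ is a target and $SK'$ is an edge,
$$g(S)\le h(S|K'')\le h(S|K_1)\le h(S|K')\le g(S).$$
So $g=h(\,\cdot\,|K_1)$. A conditional entropy function is an average of entropy functions, and $\bar\Gamma^*_n$ is closed and convex. Therefore $g\in\bar\Gamma^*_n$. ∎

The cone of polymatroids is rational and polyhedral. Every non-Shannon information inequality is therefore violated by an integer-valued polymatroid, and so yields a pattern on which the exponent of Theorem 1 can be lowered.

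Yashfe [12] proved that no algorithm decides, given $n$ and an integer vector, whether the vector lies in $\bar\Gamma^*_n$. Vectors that are not polymatroids can be rejected directly, so Theorem 9 has the following consequence.

**Corollary 10.** *No algorithm decides whether a given pattern has equal entropic and submodular widths.*

## VII. Application to Functional Dependencies

A *functional dependency* $S\to x$, where $S\cup\{x\}$ lies in an edge, requires that the values on $S$ determine the value at $x$ within the relation of that edge. For a pattern with dependencies, Definition 2 is modified by also requiring $h(x|S)=0$ for each dependency.

The maximum of $h$ on the full vertex set, over these polymatroids, is the *polymatroid bound* [9]. The maximum over the almost entropic ones is the *entropic bound* [8]. Taking a uniformly random solution shows that an instance has at most $m^b$ solutions, where $b$ is the entropic bound. PANDA lists the solutions with the polymatroid bound as its exponent [2].

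We enlarge the gap by substituting groups of variables into (1) repeatedly, in the manner of the extension rules of [5]. Nested products were used to amplify other coding gaps by Blasiak, Kleinberg, and Lubetzky [3].

We define patterns $Q_\ell$, each with a *key* of $4^{\ell+1}$ vertices that determines all the others through the dependencies. The pattern $Q_0$ is a single edge with four vertices, all in the key.

To form $Q_\ell$, take a copy $Q^e$ of $Q_{\ell-1}$ for each element $e$ of the Vámos matroid. Let the key of $Q^e$ be $\{x_{e,j}:1\le j\le4^\ell\}$. For each $j$ and each circuit $Z$ of the matroid, add the edge
$$\{x_{e,j}:e\in Z\},$$
with the dependencies that each of its vertices is determined by the rest.

If $e$ lies in the span of a set $S$ of matroid elements, then the copies indexed by $S$ determine the key of $Q^e$, and hence all of $Q^e$. We may therefore take as the new key the keys of the four copies indexed by the basis $CD$.

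Finally, let $Q_\ell^+$ be $Q_\ell$ with every pair of vertices added as an edge. All its edges have at most five vertices.

The next lemma is the standard operation of principal truncation [11].

**Lemma 11.** *Let $r$ be a matroid rank function, and let $x,y$ be elements. There is a matroid rank function $r'$ on the same set such that*

1. $r-1\le r'\le r$;
2. $r'(x)=r'(y)=r'(xy)$;
3. *$r(Sz)=r(S)$ implies $r'(Sz)=r'(S)$.*

*Proof.* If $r(xy)=0$, take $r'=r$. Otherwise put $T_0=\emptyset$, $T_1=\{x,y\}$, and
$$r'(S)=\min_{t\in\{0,1\}}\big(r(S\cup T_t)-t\big).$$
This function is integer-valued and monotone, vanishes on $\emptyset$, and satisfies property 1.

If $t,t'$ attain the minimum for $S,S'$, use $\max(t,t')$ for $S\cup S'$ and $\min(t,t')$ for $S\cap S'$. Submodularity of $r$ then gives submodularity of $r'$.

The three numbers in property 2 all equal $r(xy)-1$. Property 3 holds because $r(Sz)=r(S)$ implies $r(Szxy)=r(Sxy)$. ∎

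**Theorem 12.** *Let $\ell\ge1$ and $w=4^\ell$. The polymatroid bound and the submodular width of $Q_\ell^+$ both equal $w$. Its entropic bound is at most $(23/6)^\ell\le w^{0.97}$. All solutions of an instance can be listed in time*
$$O\big(m^{4(23/6)^{\ell-1}}\log m\big).$$

*Proof.* Every two vertices of $Q_\ell^+$ are adjacent, so every tree decomposition has a bag containing all vertices. The submodular width therefore equals the polymatroid bound. This bound is at most $4^\ell$ by induction, since four copies of $Q_{\ell-1}$ determine $Q_\ell$.

For the reverse inequality, we construct a matroid $M_\ell$ on the vertices of $Q_\ell$. It will satisfy the dependencies, give every edge rank at most 4, and have rank at least $4^{\ell+1}$. Let $M_0$ be free.

Given $M_{\ell-1}$, take the direct sum of eight copies of $M_{\ell-1}$ and $4^\ell$ copies of the Vámos matroid. For each $e$ and $j$, apply Lemma 11 to $x_{e,j}$ and the element $e$ of the $j$th Vámos copy. After these $8\cdot4^\ell$ steps, the rank is at least
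$$8\cdot4^\ell+4\cdot4^\ell-8\cdot4^\ell=4^{\ell+1}.$$
No rank has increased and no dependency has been lost. Each Vámos element now has the same span as its partner $x_{e,j}$. So the new edges have rank at most 4 and satisfy their dependencies. Deleting the Vámos elements does not change the rank, and gives $M_\ell$.

One quarter of the rank function of $M_\ell$ is edge-dominated on $Q_\ell^+$ and has total value at least $4^\ell$. This proves the first assertion.

For the entropic bound, let $a$ be that of $Q_{\ell-1}$. Let $h$ be almost entropic and edge-dominated on $Q_\ell$, satisfy the dependencies, and have total value $z$. Each copy $Q^e$ has value at most $a$. Let $A,B,C,D$ now denote the unions of the copies indexed by the four Vámos pairs.

In each of $AB,AC,BC,AD,BD$, any three copies determine the fourth. Each of these sets therefore has value at most $3a$, and conditional value at most $a$ given either of its two pairs. Each of $CD,ABC,ABD$ determines everything. Rearranging (1) gives
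$$\begin{aligned}6z&\le2h(B|A)+2h(C|B)+h(A|C)\\&\quad+h(AB)+h(BC)+2h(AC)+h(AD)+h(BD)\\&\le5a+18a.\end{aligned}$$
The entropic bound of $Q_0$ is 1, so that of $Q_\ell$ is at most $(23/6)^\ell$. The extra edges of $Q_\ell^+$ cannot increase it. Note that $\log_4(23/6)<0.97$.

To list the solutions, first solve the eight copies of $Q_{\ell-1}$ recursively, and sort each list by its key. Each list has at most $m^{(23/6)^{\ell-1}}$ entries.

Now try every combination of entries from the four lists indexed by $CD$. For each other element $e$, some circuit contains $e$ and lies in $CD\cup\{e\}$. Binary search in the corresponding relations finds the only possible value of each $x_{e,j}$. One more search finds the only possible solution of $Q^e$ with this key. Keep the resulting assignment if all searches succeed and all edges are satisfied.

There are at most $m^{4(23/6)^{\ell-1}}$ combinations, and each takes time $O(\log m)$. This dominates the cost of sorting and of the recursive calls. ∎

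## VIII. Conclusion

Submodular width is not the optimal exponent for combinatorial evaluation of joins, even when the pattern is a graph. One copy variable is enough to certify a faster algorithm, and every non-Shannon inequality certifies one for some pattern.

For the graphs $P_k$ the saving in the exponent is unbounded, but the ratio of the two exponents is only $1443/1445$. We have not determined their exact entropic width. It would be interesting to find the smallest graph with a gap, and to learn whether the ratio of the widths can be unbounded without functional dependencies.

The algorithm of Section IV relies on the core being cheap enough to solve by brute force. Whether every pattern can be evaluated in time $m^{\operatorname{entw}(G)+o(1)}$ is not settled here.
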